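\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\renewcommand\P{\mathbb P}
\def\TT{\mathbb T_n^d}
\def\A{\mathcal A}
\def\C{\mathcal C}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\def\intb{\partial_\bullet}
\def\extb{\partial_\circ}
\DeclareMathOperator{\QP}{QP}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Var}{Var}
\newcommand\heading[1]{\vspace{5pt}\noindent{\bf #1.}}

\title{Phase separation in 3-colorings of the odd torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large-scale structure of a uniformly chosen proper $3$-coloring of $(\Z/n\Z)^d$ when $d$ is large and fixed and $n$ is odd and tends to infinity. The coloring separates into three pure phases, one for each dominant color, divided by three interfaces with area of order $n^{d-1}$. This proves a conjecture of Feldheim and Peled. We also find the scaling limit. The interfaces become parallel hyperplanes, orthogonal to a main diagonal and placed independently and uniformly, so the volume fractions of the phases are uniformly distributed on the simplex.

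These results come from a description of every fixed winding sector of the associated height function, for tori of either parity. A function with winding $k\theta$, where $\theta$ is a primitive integer vector, rises through $k$ flat steps at independent uniform positions, and the number of such functions is asymptotic to $A_nz_n^k/k!$. The proof needs no information on the convexity of the step tension. Flatness and independence are derived from the lattice structure of height functions and from translation invariance.
\end{abstract}

\section{Introduction}

A proper $3$-coloring of the discrete torus $\TT=(\Z/n\Z)^d$ gives each vertex a color from $\Z/3\Z$ so that neighbors differ. Feldheim and Peled \cite{FP} showed that for even $n$ and large $d$ a uniformly chosen coloring lies in a single \emph{pure phase}: one color covers nearly all of one bipartition class, and the other two colors share the second class. This paper treats odd $n$. The torus is then not bipartite, and no pure phase can fill it. The first open problem in \cite[Section 8]{FP} predicts that three pure phases coexist, with distinct dominant colors, and that any two of them meet along one long interface. We prove this, and we find the shapes and the random sizes of the three regions.

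The limit is described by the following random data. Let $\theta$ be uniform in $\{-1,1\}^d$. Independently, cut the circle $\R/\Z$ at three independent uniform points. Call a uniformly chosen one of the resulting arcs $J_0$, and call the next two, in cyclic order, $J_1$ and $J_2$.

\begin{theorem}\label{thm:main}
There exist $d_0,c>0$ such that for each $d\ge d_0$ there is a constant $C_d$ with the following property. Put $\delta_d=\exp(-cd/\log^2d)$. For every $\eps>0$ and all sufficiently large odd $n$, a uniformly chosen proper $3$-coloring of $\TT$ can be coupled with $(\theta,J_0,J_1,J_2)$ so that, with probability at least $1-\eps$, the torus has a partition into connected sets $R_0,R_1,R_2$ satisfying, for each $i\in\Z/3\Z$:
\begin{enumerate}
\item \emph{(Pure phases)} $R_i$ induces a bipartite graph. Color $i$ covers a proportion at least $1-\delta_d$ of one of its classes. Each other color covers a proportion at least $\frac12-\delta_d$ of the second class.
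\item \emph{(Interfaces)} Every edge from $R_i$ to $R_{i+1}$ leads from color $i$ to color $i+1$. These edges are the projection of a single minimal cutset of $\Z^d$, and their number lies between $n^{d-1}$ and $C_dn^{d-1}$.
\item \emph{(Shape)} For every $x\in R_i$, the point $\theta\cdot x/n\bmod1$ is within distance $\eps$ of $J_i$.
\end{enumerate}
\end{theorem}

The first two items are the conjecture of \cite{FP}. The third says that the regions are diagonal slabs. In particular, $n^{-d}(|R_0|,|R_1|,|R_2|)$ is asymptotically uniform on the simplex $\{a_i\ge0,\ a_0+a_1+a_2=1\}$. So each phase takes a macroscopic share of the torus, and this share remains random in the limit.

\subsection{Relation with height functions}

A \emph{height function} on a graph is an integer-valued function which changes by $\pm1$ along each edge. A height function on $\Z^d$ has \emph{slope} $m\in\Z^d$ if
\[
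h(x+nz)=h(x)+m\cdot z\qquad\text{for all }x,z\in\Z^d.
\]
Such functions exist exactly when $\|m\|_\infty\le n$ and all coordinates of $m$ have the parity of $n$. In that case we call $n$ \emph{admissible} for $m$. Let $Z_m$ be the number of height functions of slope $m$ with $h(0)=0$, and let $\P_m$ be the uniform measure on them.

Reduction modulo $3$ is a bijection from the height functions with $h(0)=0$ and slope in $3\Z^d$ to the proper $3$-colorings of $\TT$ which vanish at $0$. See \cite[Propositions 2.1 and 2.2]{FP}, where the parity of $n$ serves only to determine the parity of the slope. Thus each coloring has a slope. For even $n$ it is typically zero, by \cite[Theorem 1.2]{FP}. For odd $n$ it lies in $(3+6\Z)^d$, and we show that it is typically as small as possible.

\begin{theorem}\label{thm:slope}
For each $d\ge d_0$ there is a $c_d>0$ such that, for all sufficiently large odd $n$, a uniformly chosen proper $3$-coloring of $\TT$ has slope in $\{-3,3\}^d$ with probability at least $1-\exp(-c_dn^{d-1})$.
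\end{theorem}

It remains to understand $\P_m$ for $m\ne0$. We do this for every fixed $m$ and both parities of $n$. Write $m=k\theta$, where $k\ge1$ and $\theta$ is \emph{primitive}, meaning that its coordinates have no common divisor.

\begin{theorem}\label{thm:steps}
Let $d\ge d_0$ and $m=k\theta$. There is a $C=C(d,m)$ such that the following holds for every $\eps>0$ and all sufficiently large admissible $n$. A sample $h$ from $\P_m$ can be coupled with an increasing sequence $(t_j)_{j\in\Z}$, which satisfies $t_{j+k}=t_j+1$ and reduces modulo $1$ to a set of $k$ independent uniform points, so that with probability at least $1-\eps$:
\begin{enumerate}
\item \emph{(Steps)} There are nested sets $U_j\subset U_{j+1}\subset\Z^d$, with $U_j+nz=U_{j+m\cdot z}$ for $z\in\Z^d$, such that $U_j$, $U_j^c$ and $U_{j+1}\setminus U_j$ are connected and
\[
\{x:\theta\cdot x\le(t_j-\eps)n\}\subset U_j\subset\{x:\theta\cdot x\le(t_j+\eps)n\}.
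\]
Every edge leaving $U_j$ leads from height $j-1$ to height $j$. These edges project to between $n^{d-1}$ and $Cn^{d-1}$ edges of $\TT$.
\item \emph{(Pure phases)} Every component of $\{h\ne j\}$ which meets the slab $\{t_j+\eps\le\theta\cdot x/n\le t_{j+1}-\eps\}$ has diameter at most $\log^2n$. In each cube of side $\lfloor\sqrt n\rfloor$ in this slab, $h=j$ on a proportion at least $1-\delta_d/2$ of one bipartition class, and each of the heights $j\pm1$ covers a proportion at least $\frac12-\delta_d/2$ of the other class.
\end{enumerate}
\end{theorem}

The steps behave as an ideal gas. The same is true at the level of counting.

\begin{theorem}\label{thm:count}
Let $d\ge d_0$ and let $\theta$ be primitive. Let $n\to\infty$ through integers of a fixed parity; if this parity is odd, assume that the coordinates of $\theta$ are odd. There are numbers $A_n,z_n>0$ and constants $C,c>0$, depending on $d$ and $\theta$, such that $e^{-Cn^{d-1}}\le z_n\le e^{-cn^{d-1}}$ for large $n$ and
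\[
Z_{k\theta}=(1+o(1))\,A_n\,\frac{z_n^k}{k!}\qquad\text{for every fixed $k\ge0$ with the parity of $n$.}
\]
\end{theorem}

\subsection{Remarks and extensions}

Theorems \ref{thm:steps} and \ref{thm:count} also add to what is known for even $n$, where one may take $A_n=Z_0$. The results of \cite{FP} bound $Z_m/Z_0$ from above. They do not describe the functions of non-zero slope.

In physical language, Theorem \ref{thm:steps} establishes complete wetting: an interface between two non-consecutive heights splits into unit steps separated by macroscopic layers. The law of the layers depends on factors of order one in partition functions, so it cannot be read from a large deviation principle of surface order. Such a principle would not give flatness either, without knowing that the step tension is strictly convex in the direction $\theta$. Our proof does not use the step tension.

The assumption $d\ge d_0$ enters only through Peled's estimate for level sets, Theorem \ref{thm:peled} below. We do not treat low dimensions, and we locate the interfaces only to within distance $o(n)$.

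\subsection{Background and related works}

Long-range order for $3$-colorings of $\Z^d$ in high dimensions is due to Peled \cite{P} and to Galvin, Kahn, Randall and Sorkin \cite{GKRS}. After the even torus was treated in \cite{FP}, long-range order was extended to positive temperature by Feldheim and Spinka \cite{FS} and to more colors by Peled and Spinka \cite{PS}. In these works the boundary conditions allow a single phase to fill the system.

Odd tori have been considered in the opposite regime, with $n$ fixed and $d\to\infty$. Jenssen and Keevash \cite{JK} analyzed homomorphisms from even tori in that regime and asked about odd ones. Arras and Joos \cite{AJ} gave lower bounds on the number of independent sets in odd tori, and showed that the maximum independent sets consist of diagonal layers. We know of no earlier structure theorem for odd tori in fixed dimension.

The study of gases of steps was proposed by Bricmont, El Mellouki and Fr\"ohlich \cite{BEF}. The closest recent work is that of Adhikari, Gheissari and Peled \cite{AGP}. They treat convex height functions at a fixed positive density of steps, assuming that the slope vanishes in two coordinates in which the interaction is strong. Using a form of reflection positivity, they show that the steps are rigid and maximally separated. Our setting has boundedly many steps and an arbitrary rational normal. On the odd torus no coordinate of the slope vanishes, and the spacings turn out to be random.

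Several ideas below are borrowed. Swapping clusters between two samples, and the log-concavity of height differences, are central in Sheffield's work \cite{Sh}; see also \cite{vdB} for disagreement percolation and \cite{BHM} for reflection of clusters. The martingale bound in Proposition \ref{prop:flat} follows Cohn, Elkies and Propp \cite{CEP}. Lemma \ref{lem:clear} is a probabilistic version of De Giorgi's density estimates, in the spirit of \cite{CC}. Combining translations with maxima and minima is familiar from Aubry--Mather theory \cite{M}.

\subsection{Proof of Theorem \ref{thm:main}}

We deduce the main theorem from Theorems \ref{thm:slope} and \ref{thm:steps}. By Theorem \ref{thm:slope} and symmetry, up to an error $o(1)$ in total variation the coloring is $h+a\bmod 3$, where $\theta$ is uniform in $\{-1,1\}^d$, $h$ is sampled from $\P_{3\theta}$, and $a$ is an independent uniform color. Apply Theorem \ref{thm:steps} with a parameter $\eps'$ so small that, with probability at least $1-\eps/2$, its conclusions hold and all gaps $t_{j+1}-t_j$ exceed $\sqrt{\eps'}$. Let $J_{j+a}$ be the arc $(t_j,t_{j+1})$ and let $R_{j+a}$ be the projection of $U_{j+1}\setminus U_j$. Both depend only on $j\bmod3$, and the arcs have the required law.

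Items 2 and 3 and the connectedness of the regions follow from the first item of Theorem \ref{thm:steps}. The sets $U_{j+1}\setminus U_j$ which project to a given region are pairwise non-adjacent. Two vertices of one such set with the same projection differ by $nz$ with $\theta\cdot z=0$, so they have equal heights. Hence the parity of $h$ on $U_{j+1}\setminus U_j$ defines a bipartition of $R_{j+a}$. Cubes of the kind appearing in the second item of Theorem \ref{thm:steps} tile all but a proportion $O(\sqrt{\eps'})$ of this region. For small $\eps'$ this gives item 1. \qed

\section{Preliminaries and Overview}

\subsection{Preliminary definitions}

\heading{Sets} We write $|x|$ for the $\ell^1$ norm, which is also used to measure diameters, and $\one=(1,\dots,1)$. For a vertex set $U$, let $\partial U$ be the set of edges leaving $U$. Let $\intb U$ and $\extb U$ be the sets of their endpoints inside and outside $U$. The \emph{clusters} of a set are its connected components.

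\heading{Height functions} Let $\QP_m$ be the set of height functions of slope $m$ with $h(0)$ \emph{even}. It is closed under pointwise maximum and minimum, written $\vee$ and $\wedge$. Under $\P_m$ the gradient of $h$ is invariant under translations. Moreover, if $h$ is normalized at a corner of a cube of side at most $n$, then given its values on the boundary of the cube it is uniform inside. We use this Markov property for events which involve only differences of heights, so the normalization does not matter. A connected graph with $N$ vertices has at most $2^N$ height functions with a given value at a given vertex.

\heading{Constants} The dimension $d$ is large and fixed. Positive constants $C,c$ may change from line to line and may depend on $d$ and $m$, unless stated otherwise. We set
\[
\ell=\log^2n,\qquad p=2d^2 .
\]
An event is \emph{overwhelming} if it fails with probability smaller than every negative power of $n$.

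\subsection{Three known results}

Let $h$ be uniform among the height functions on a torus $\mathbb T_N^d$, with $N$ even, which take prescribed non-positive values on a non-empty set $P$. Let $A$ be the union of the clusters of $\{h\le0\}$ which meet $P$. The clusters of $A^c$ are called \emph{islands}. Write $I(x)$ for the island containing $x$, with $I(x)=\emptyset$ for $x\in A$.

\begin{theorem}[{Peled \cite[Theorem 2.8]{P}}]\label{thm:peled}
There are absolute constants $d_0,c>0$ such that for $d\ge d_0$, all such boundary conditions, all vertices $x_1,\dots,x_r$ and all $L_1,\dots,L_r\ge1$,
\[
\P\big(\text{the $I(x_i)$ are distinct and }|\partial I(x_i)|=L_i\text{ for all }i\big)\le d^r\exp\Big(-\frac{c\sum_i L_i}{d\log^2d}\Big).
\]
\end{theorem}

For a vertex set $S$ let $I(S)=\bigcup_{x\in S}I(x)$. Choose one representative in $S$ for each island, and sum over the representatives and the boundary sizes. This gives constants depending only on $d$ such that
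\begin{equation}\label{eq:multi}
\E\exp\big(c|\partial I(S)|\big)\le C^{|S|}.
\end{equation}

A function $q:\Z^N\to[0,\infty)$ is \emph{log-supermodular} if $q(\alpha)q(\beta)\le q(\alpha\vee\beta)q(\alpha\wedge\beta)$ for all $\alpha,\beta$. Indicators of sublattices are examples. For sets $A,B$ write $A\vee B=\{\alpha\vee\beta:\alpha\in A,\beta\in B\}$, and define $A\wedge B$ likewise.

\begin{theorem}[Ahlswede--Daykin \cite{AD}, Holley \cite{H}]\label{thm:AD}
If $q$ is log-supermodular, then $q(A)q(B)\le q(A\vee B)q(A\wedge B)$ whenever these masses are finite. Moreover, the conditional law of the remaining coordinates given the first $i$ coordinates is stochastically increasing in the values conditioned on, among values of positive finite mass.
\end{theorem}

\begin{theorem}[Klartag--Lehec \cite{KL}]\label{thm:KL}
For finite $A,B\subset\Z^N$,
\[
|A|\,|B|\le\big|\{\lfloor\tfrac{\alpha+\beta}2\rfloor:\alpha\in A,\beta\in B\}\big|\cdot\big|\{\lceil\tfrac{\alpha+\beta}2\rceil:\alpha\in A,\beta\in B\}\big|,
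\]
where rounding is done in each coordinate.
\end{theorem}

\subsection{Most colorings have minimal slope}

Here we deduce Theorem \ref{thm:slope} from Theorem \ref{thm:count}.

\begin{lemma}\label{lem:convex}
For all $m,v\in\Z^d$ we have $Z_{m+2v}Z_{m-2v}\le Z_m^2$.
\end{lemma}

\begin{proof}
Let $h,h'$ vanish at $0$ and have slopes $m\pm2v$. Their average is integer-valued, has slope $m$, and changes by at most $1$ along each edge. Subtract $1$ from it at those $x$ where its parity differs from that of $|x|$. The result has slope $m$, and its increments are odd and at most $2$ in absolute value. So it is a height function. The same holds if we add $1$ instead. Now encode $h$ by the integers $(h(x)-|x|)/2$, $x\in\{0,\dots,n-1\}^d$. The two functions just constructed are encoded by the two rounded midpoints, and Theorem \ref{thm:KL} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
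Let $n$ be odd and put $\Phi(m)=-\log Z_m$ for $m$ with odd coordinates. This function is convex along lines, by Lemma \ref{lem:convex}, and invariant under signed permutations. Therefore it is non-decreasing in each $|m_i|$. For the same reason it does not increase when $2$ is transferred from a coordinate to a smaller one.

Let $\theta'=(3,1,\dots,1)$ and $D(k)=\Phi(k\theta')-\Phi(k\one)$ for odd $k\ge1$. Monotonicity gives $D(1)\ge0$. Fix an odd $K\ge d$. Transferring $2$ from the first coordinate of $K\theta'$ to each other coordinate shows that $\Phi(K\theta')\ge\Phi((K+2)\one)$. Hence $D(K)\ge cn^{d-1}$, by Theorem \ref{thm:count} for the direction $\one$. By the same theorem for both directions, $D$ is affine on $\{1,3,\dots,K\}$ up to an error $o(1)$. It follows that $D(3)\ge cn^{d-1}$ for large $n$.

Every $m\in(3+6\Z)^d\setminus\{-3,3\}^d$ has $Z_m\le Z_{3\theta'}\le e^{-cn^{d-1}}Z_{3\cdot\one}$. At most $(2n+1)^d$ slopes occur, and the theorem follows.
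\end{proof}

\subsection{Proof overview}

Section \ref{sec:zero} studies a pure phase. Its main result says that if the clusters of $\{h\ne j\}$ entering a large cube have small volume, then they do not reach the middle of the cube at all. Section \ref{sec:area} shows that under $\P_m$ the long level surfaces have total area $O(n^{d-1})$. Together these imply that a small macroscopic cube is likely to lie in a single phase.

In Section \ref{sec:limit} we pass to a subsequential limit, an integer-valued random field $u$ on $\R^d$. Its law is translation invariant and log-supermodular. If the directions in which $u$ is monotone had empty interior, then maxima and minima of possible configurations would produce a thin spike, which Section \ref{sec:zero} forbids. So the steps of $u$ are Lipschitz graphs. A martingale argument then shows that a random Lipschitz graph with a log-supermodular, translation invariant law must be flat. Log-supermodularity also prevents steps from coinciding.

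In Section \ref{sec:exchange} we cut two independent samples along surfaces on which they agree and exchange the slabs in between. This gives a functional equation for the law of the positions, whose only solution is uniform. It also compares different values of $k$.

\section{The Pure Phase}\label{sec:zero}

\subsection{Zero boundary values}

A \emph{domain} is a finite set $D\subset\Z^d$ such that $\extb D$ lies in one bipartition class. In this section we call that class even. Let $h$ be a uniform height function on $D\cup\extb D$ which vanishes on $\extb D$. Let $\C(x)$ be the cluster of $x$ in $\{h\ne0\}$, and $\C(S)=\bigcup_{x\in S}\C(x)$. We use two simple facts. Given $|h|$, the signs of the clusters are independent and uniform. Also, after revealing $\C(x)$ and the values on it, or the fact that $h(x)=0$, the undetermined vertices again form a domain with zero boundary values.

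Embed $D$ in a large even torus, and prescribe the values $0$ and $-1$ at the even and odd vertices outside $D$. Theorem \ref{thm:peled} then applies to $h$ and to $-h$. This defines positive and negative islands $I^\pm(x)$, and $\C(x)\subset I^+(x)\cup I^-(x)$.

\begin{lemma}\label{lem:tail}
There is an absolute $c_0>0$ such that, with $\delta=\exp(-c_0d/\log^2d)$, for all $r\ge1$ and $S\subset D$,
\[
\P(\diam I^\pm(x)\ge r)\le\tfrac12\delta^r,\qquad \P(\diam\C(x)\ge r)\le\delta^r,\qquad \E\exp\big(c|\C(S)|^{\frac{d-1}d}\big)\le C^{|S|}.
\]
\end{lemma}

\begin{proof}
Let $I$ be a positive island of diameter $r\ge1$. Since $h=1$ on $\intb I$, the island contains all neighbors of its even vertices. Take $x,y\in I$ at distance $r$, and reflect the axes so that $x\le y$. For at least $d-1$ indices $j$, the form $\sum_{i\ne j}w_i$ increases by at least $r/2$ from $x$ to $y$. It therefore takes at least $r/4$ values at the even vertices $w$ of a path from $x$ to $y$ in $I$. The neighbors $w+e_i$, $i\ne j$, show that the projection of $I$ along $e_j$ has at least $(d-1)r/4$ points. Hence $|\partial I|\ge(d-1)^2r/2$. Summing Theorem \ref{thm:peled} over these boundary sizes gives the first bound, and the second follows. The third follows from \eqref{eq:multi}, the isoperimetric inequality $|U|^{(d-1)/d}\le|\partial U|$, and Cauchy--Schwarz.
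\end{proof}

We take $d_0$ so large that $\delta\le d^{-3}$, and choose the constant in Theorem \ref{thm:main} so that $\delta_d\ge6\delta$. An even vertex with $h\ne0$ lies in a cluster of diameter at least $2$. So each even vertex vanishes with probability at least $\frac12$, in any domain.

\begin{lemma}\label{lem:typical}
There is a $\Lambda_0=\Lambda_0(d)$ with the following property. Let $D,D'$ be domains in a cube of side $n$, with the same even class. Let $h,h'$ be independent and uniform on them with zero boundary values, and let $W\subset D$ have at least $n$ vertices. The following events are overwhelming, uniformly in these choices.
\begin{enumerate}
\item[(a)] All positive and negative islands of $h$ have diameter at most $\ell$.
\item[(b)] $|\{x\in W:|h(x)|\ge2\}|\le\delta|W|$ and $\sum_W|h|^p\le\Lambda_0|W|$. Both $|\sum_Wh|$ and $|\sum_W\sgn h|$ are at most $|W|^{2/3}$.
\item[(c)] Every path in $D\cap D'$ on which $h\ne h'$ has diameter at most $\ell$.
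\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is a union bound. For (b), go through $W$ in order and reveal the cluster of each vertex not yet determined. A cluster of diameter $r$ has at most $(2d+1)^r$ vertices, and $|h|\le r+1$ on it. By Lemma \ref{lem:tail}, each step contributes in conditional expectation at most $\sum_{r\ge2}(2d+1)^r\delta^r\le\delta/2$ to the first count, and at most a constant to the second sum. By (a) we may ignore clusters of diameter above $\ell$. Each contribution is then at most a power of $\ell$, and Azuma's inequality gives the first two bounds. The last two follow from Hoeffding's inequality for the signs of the clusters.

For (c), consider a path on which $h\ne h'$ whose endpoints are at distance greater than $\ell$. Each of its even vertices lies in a cluster of $h$ or of $h'$ with diameter at least $2$. Let $y_1$ be the first even vertex. Given $y_i$, choose such a cluster $\C_i\ni y_i$, of diameter $r_i$, and let $y_{i+1}$ be the first even vertex after the last visit of the path to $\C_i$. The clusters are distinct, $|y_{i+1}-y_i|\le 2r_i$, and $s=\sum r_i\ge\ell/3$. Fix the $y_i$, the $r_i$, and which of $h,h'$ each cluster belongs to. Revealing the clusters in turn bounds the probability of these data by $\delta^s$. For given $y_1$ and $s$ there are at most $4^s(2d+1)^{2s}$ choices of the data. As $4(2d+1)^2\delta\le\frac12$, part (c) follows.
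\end{proof}

\subsection{Pure cubes}

For a lattice cube $Q=x+[-R,R]^d$, write $2Q=x+[-2R,2R]^d$. Given a height function $h$, let $K_j(Q)$ be the union of the clusters of $\{y\in2Q:h(y)\ne j\}$ which meet $\intb(2Q)$. We say that $Q$ is \emph{$j$-pure} if its distance from $K_j(Q)$ exceeds $1$, and \emph{pure} if it is $j$-pure for some $j$. Condition on $K_j(Q)$ and on the values of $h$ on $K_j(Q)\cup\intb(2Q)$. Then $h-j$ is uniform, with zero boundary values, on the domain of undetermined vertices of $2Q$. If $Q$ is $j$-pure, this domain contains $Q$.

Call $h\in\QP_m$ \emph{good} if, for every $j$ and every $j$-pure cube $Q$ with $\sqrt n\le R\le n/4$, parts (a) and (b) of Lemma \ref{lem:typical} hold for $h-j$ on this domain, for all cubes $W\subset Q$ with at least $n$ vertices. Up to periodicity there are polynomially many conditions, so under $\P_m$ goodness is overwhelming. In the same way, for two independent samples, possibly of different slopes, the following is overwhelming:
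\begin{equation}\label{eq:pair}
\begin{gathered}
\text{if such a cube $Q$ is $j$-pure for $h$ and $j'$-pure for $h'$, with $j-j'$ even,}\\
\text{then every path in $Q$ on which $h-h'\ne j-j'$ has diameter at most $\ell$.}
\end{gathered}
\end{equation}

The next lemma gives a criterion for purity in terms of volume.

\begin{lemma}\label{lem:clear}
For every $\Lambda\ge1$ there is an $\eps(\Lambda)\in(0,1)$ such that the following holds for large $R$. Let $h$ be uniform on $2Q$ with arbitrary boundary values. The probability that for some $j$
\[
\sum_{2Q}|h-j|^p\le\Lambda R^d,\qquad|K_j(Q)|\le\eps(\Lambda)R^d,\qquad\text{and $Q$ is not $j$-pure}
\]
is at most $\exp(-R^{1/3})$.
\end{lemma}

\begin{proof}
Only $O(R)$ values of $j$ can be taken by $h$, so we may fix $j=0$ and use a union bound. Let $K=K_0(Q)$, let $Q_r$ be the concentric cube of radius $r$, and put
\[
V(r)=|K\cap Q_r|,\qquad\Psi(r)=\sum_{x\in K\cap Q_r}|h(x)|^d .
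\]
We claim that for each $R<r\le2R$, except with probability $e^{-c\sqrt R}$,
\begin{equation}\label{eq:cut}
V(r-1)^{\frac{d-1}d}\le C\big(\Psi(r)-\Psi(r-1)\big)+\sqrt R .
\end{equation}

Reveal the boundary values. Reveal also the vertices joined to the boundary by a path in $\{h\ne0\}\setminus Q_{r-1}$, their heights, and their neighbors outside $Q_{r-1}$. Let $S$ be the set of these joined vertices which lie in $Q_r$, and let $D$ be the unrevealed set. Then $h$ is uniform on $D$, and it vanishes on $\extb D\setminus S$. Every vertex of $K\cap Q_{r-1}$ is joined to $S$ within $\{h\ne0\}\cap(D\cup S)$.

Fix a height function $\xi$ on $\Z^d$ consistent with what was revealed. Put
\[
g(x)=\max_{y\in S}\big(|\xi(y)|-|x-y|\big),\qquad W=\{g>0\}.
\]
Then $g$ is a height function, $g\le|\xi|$, and $g=|\xi|$ on $S$. In particular $\xi$ does not vanish on $W$, and $\extb W$ is even. Moreover $|W|\le C\sum_{y\in S}|\xi(y)|^d\le C(\Psi(r)-\Psi(r-1))$.

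The set $D\cup W$ is a domain. Let $h'$ be uniform on it with zero boundary values. Conditioned on $h'=\xi$ on $S$, its restriction to $D$ has the law of $h$. We bound the probability of this condition from below. Conditioning on one vertex at a time, $h'$ vanishes on $\extb W$ with probability at least $2^{-2d|W|}$. Given that, $h'$ equals $g\sgn\xi$ on $W$ with probability at least $2^{-|W|}$. By Lemma \ref{lem:tail} and $|S|\le|W|$, the conditional probability that $V(r-1)^{(d-1)/d}\ge t$ is therefore at most $C^{|W|}e^{-ct}$. This proves the claim.

Suppose now that \eqref{eq:cut} holds for all $r$, together with the three conditions of the lemma. As $Q$ is not $0$-pure, $V(r)\ge R/2$ for $r\ge3R/2$. In this range the term $\sqrt R$ can be absorbed into the left side. For integers $3R/2\le a<b\le2R$, sum \eqref{eq:cut} over $a<r\le b$ and apply H\"older's inequality:
\[
(b-a)V(a)^{\frac{d-1}d}\le C\Psi(b)\le C(\Lambda R^d)^{\frac1{2d}}V(b)^{1-\frac1{2d}}.
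\]
With $v=V/R^d$ and $\gamma=\frac{2d-1}{2d-2}>1$, this gives
\[
v(a)\le C_\Lambda\Big(\frac R{b-a}\Big)^2v(b)^\gamma.
\]
Put $v_i=2^{-i}\eps(\Lambda)$, $r_0=2R$ and $r_{i+1}=r_i-\lceil(2C_\Lambda v_i^{\gamma-1})^{1/2}R\rceil$. If $\eps(\Lambda)$ is small and $R$ is large, then $r_i\ge3R/2$ for all $i\le\lceil d\log_2R\rceil$. By induction $v(r_i)\le v_i$ for these $i$. For the last of them $V(r_i)<1$, a contradiction.
\end{proof}

\section{The Total Area of the Steps}\label{sec:area}

Let $B=\{0,\dots,n\}^d$, and let $h$ be a height function on $B$. Call a subset of $B$ \emph{attached} if it meets $\intb B$. Let $A_j$ be the union of the attached clusters of $\{h\le j\}$. Let $\hat A_j$ be obtained from $A_j$ by adding the unattached clusters of $B\setminus A_j$. These sets increase with $j$. Define
\[
\hat h(x)=\min\{j:x\in\hat A_j\},
\]
and let $\A(h)$ be the number of edges of $B$ along which $\hat h$ changes. An edge from $\hat A_j$ to $B\setminus\hat A_j$ starts in $A_j$ and leads from height $j$ to height $j+1$. We thus have the following properties.
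\begin{gather}
\text{$\hat h=h$ on $\intb B$, and at both ends of every edge along which $\hat h$ changes.}\label{eq:hat1}\\
\text{Attached clusters of $\{h\le j\}$ and $\{h>j\}$ lie in $\{\hat h\le j\}$ and $\{\hat h>j\}$, respectively.}\label{eq:hat2}
\end{gather}
For $h\in\QP_m$ we extend $\hat h$ to $\Z^d$ so that $\hat h-h$ is $n$-periodic. Then $\A(h)\ge\|m\|_\infty n^{d-1}$.

\subsection{The area bound}

Let $F_n$ be the number of height functions on $B$ with $h(0)=0$.

\begin{propos}\label{prop:area}
\begin{enumerate}
\item[(a)] At most $e^{Cn^{d-1}-ct}F_n$ of these functions have $\A(h)\ge t$. Here $C,c$ depend only on $d$.
\item[(b)] For fixed $m$ and large admissible $n$, we have $Z_m\ge e^{-Cn^{d-1}}F_n$.
\end{enumerate}
\end{propos}

\begin{proof}
There are at most $2^{|\intb B|}$ boundary conditions $\xi$ with $\xi(0)=0$. Let $N_\xi$ be the number of extensions of $\xi$ to $B$, and $N_\xi(t)$ the number with $\A\ge t$.

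(a) Fix $\xi$. The torus $\mathbb T_{2n}^d$ consists of $2^d$ reflected copies of $B$. Let $\Sigma$ be the union of their boundaries, and copy $\xi$ to $\Sigma$ by reflection. Let $h$ be uniform among the height functions on this torus which agree with $\xi$ at one fixed minimum point of $\xi$. There are at most $F_n^{2^d}$ of them.

For $j\ge\min\xi$ put $P_j=\{\xi\le j\}$ and $S_j=\{\xi=j+1\}$. Let $A_j^*$ be the union of the clusters of $\{h\le j\}$ meeting $P_j$, with $A_j^*=\emptyset$ for $j<\min\xi$. Let $\Gamma_j$ be the edge boundary of the union of the clusters of $(A_j^*)^c$ which meet $S_j$. Condition on $A_{j-1}^*$, on the heights there, and on the event that $h=\xi$ on $P_j$. This determines all earlier $\Gamma_i$. The conditional law is uniform with prescribed values, all at most $j$, on $A^*_{j-1}\cup\extb A^*_{j-1}\cup P_j$. The clusters of $\{h\le j\}$ meeting this set form exactly $A_j^*$. By \eqref{eq:multi} for $h-j$, the conditional expectation of $e^{c|\Gamma_j|}$ is at most $C^{|S_j|}$. Integrating out the levels from the top down gives
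\[
\E\Big[\exp\Big(c\sum_j|\Gamma_j|\Big);\ h=\xi\text{ on }\Sigma\Big]\le C^{|\Sigma|}.
\]
Suppose that $h=\xi$ on $\Sigma$. Then $A_j^*$ restricts to $A_j$ in each copy of $B$. Since $\Sigma$ is connected, every cluster of $(A_j^*)^c$ which meets $\Sigma$ also meets $S_j$. So $\sum_j|\Gamma_j|$ is at least the value of $\A$ in any one copy. The copies can be filled independently, and hence
\[
N_\xi(t)^{2^d}\le C^{|\Sigma|}e^{-ct}F_n^{2^d}.
\]
Take roots and sum over $\xi$.

(b) Suppose that $\xi$ takes at least three values, the largest being $a+1$. Reflect about height $a$ all clusters of $\{h\ne a\}$ which meet $\{\xi=a+1\}$. This maps the extensions of $\xi$ injectively to the extensions of a boundary condition with fewer values. Repeating, we see that $N_\xi$ is largest when $\xi$ takes just the values $0$ and $1$.

Apply this to $B'=\{0,\dots,n-L\}^d$ with $L=\|m\|_\infty+1$. At least $e^{-Cn^{d-1}}F_{n-L}\ge e^{-Cn^{d-1}}F_n$ height functions $g$ on $B'$ have $g(0)=0$ and boundary values in $\{0,1\}$. Define $g$ on $B'+n\Z^d$ by $g(x+nz)=g(x)+m\cdot z$. Boundary points of $B'$ and $B'+nz$, for $z\ne0$, are at distance at least $L|z|\ge1+|m\cdot z|$. So $g$ is $1$-Lipschitz. Also $g(x)\equiv|x|\pmod2$. Therefore $x\mapsto\min_y(g(y)+|x-y|)$ extends $g$ to an element of $\QP_m$.
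\end{proof}

It follows that under $\P_m$ we have $\E\A\le Cn^{d-1}$, and that $\A\le Cn^{d-1}$ is overwhelming.

\subsection{Small cubes are pure}

In this subsection $m$ is fixed and $h$ is sampled from $\P_m$.

\begin{lemma}\label{lem:unattached}
For $x\in B$ and $r\ge1$, the probability that for some $j$ the vertex $x$ lies in an unattached cluster of $\{y\in B:h(y)\ne j\}$ of diameter at least $r$ is at most $4\delta^r$.
\end{lemma}

\begin{proof}
Let $K_j$ be the union of the attached clusters of $\{h\ne j\}$, and let $N=\sum_j\P(x\notin K_j)$, a finite sum. Revealing $K_j$ leaves a domain with boundary values $j$. By Lemma \ref{lem:tail}, the probability in question is at most $\delta^rN$. If $x\notin K_j$, then either $|h(x)-j|\le1$ or the cluster of $x$ has diameter at least $2$. So $N\le3+\delta^2N$, and $N\le4$.
\end{proof}

By \eqref{eq:hat2}, if $\hat h(x)=j$ then $x$ is in no attached cluster of $\{h\ne j\}$. Hence $|h(x)-\hat h(x)|$ has exponential tails, uniformly in $x$ and $n$. It is also overwhelming that
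\begin{equation}\label{eq:attached}
\text{for every $j$, all clusters of $\{y\in B:h(y)\ne j\}$ of diameter above $\ell$ are attached.}
\end{equation}

\begin{lemma}\label{lem:moments}
For all $x,y\in B$ we have $\E|h(x)-h(y)|^{2p}\le C$.
\end{lemma}

\begin{proof}
For $0\le t\le n$, averaging over translations gives
\[
\E|h(te_i)-h(0)|\le2\max_x\E|h(x)-\hat h(x)|+tn^{-d}\,\E\A\le C.
\]
So $\E|h(x)|\le C$ for $x\in B$. Let $w(a)=\P(h(x)=a)$. For $b\ge a+4$, apply Theorem \ref{thm:AD} to the subsets $\{h(0)=0,h(x)=a\}$ and $\{h(0)=-2,h(x)=b-2\}$ of $\QP_m$. This gives $w(a)w(b)\le w(a+2)w(b-2)$. Thus $w$ is log-concave on a coset of $2\Z$. A log-concave law with bounded first absolute moment has uniformly exponential tails, and the lemma follows.
\end{proof}

\begin{propos}\label{prop:pure}
Let $Q$ be any cube of radius $R=\lfloor\rho n\rfloor$. Then
\[
\lim_{\rho\to0}\ \liminf_{n\to\infty}\ \P_m(Q\text{ is pure})=1 .
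\]
\end{propos}

\begin{proof}
The probability does not depend on the position of $Q$. The box $B$ contains $c\rho^{-d}$ disjoint translates of $2Q$. So we may assume that $2Q\subset B$ and that the expected number of edges of $2Q$ along which $\hat h$ changes is at most $C\rho R^{d-1}$. Let $y$ be a uniform vertex of $2Q$, and put $j=\hat h(y)$. Join $y$ to each other vertex by changing one coordinate at a time. A given edge is used by a proportion $O(R^{1-d})$ of all pairs, so
\[
\E|\{x\in2Q:\hat h(x)\ne j\}|\le C\rho R^d .
\]
On the event \eqref{eq:attached}, a vertex of $K_j(Q)$ at distance above $\ell$ from $\intb(2Q)$ lies in an attached cluster, and so has $\hat h\ne j$. Hence $\E|K_j(Q)|\le(C\rho+o(1))R^d$. Lemma \ref{lem:moments} and the tails of $h-\hat h$ give $\E\sum_{2Q}|h-j|^p\le CR^d$. By Markov's inequality and Lemma \ref{lem:clear}, $Q$ fails to be pure with probability at most $C/\Lambda+C\rho/\eps(\Lambda)+o(1)$. Let $\rho\to0$ and then $\Lambda\to\infty$.
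\end{proof}

\section{The Scaling Limit}\label{sec:limit}

Fix a primitive $\theta$ and $m=k\theta$, now allowing $k=0$. Fix also an infinite sequence of admissible $n$. We construct a limit along a subsequence and prove that its steps are flat and distinct.

\subsection{The limiting field}

For $x\in\R^d$, let $\Box(x,\rho)=x+[-\rho,\rho]^d$, and let $Q_n(x,\rho)$ be the lattice cube with center $\lfloor nx\rfloor$ and radius $\lfloor\rho n\rfloor$. Let $u_n(x)$ be the integer nearest to the average of $h$ over $Q_n(x,n^{-1/2})$. For fixed $\rho\le\frac14$ and large $n$, Lemma \ref{lem:typical}(b) shows that
\begin{equation}\label{eq:label}
\text{if $h$ is good and $Q_n(x,\rho)$ is $j$-pure, then $u_n=j$ on $\Box(x,\rho/2)$.}
\end{equation}
By Lemma \ref{lem:moments}, $\E|u_n(x)-m\cdot x|\le C$ for all $x$. Pass to a subsequence along which $(u_n(x))_{x\in\Q^d}$ converges in law to a field $u$. Couple the height functions with $u$ so that the convergence is almost sure.

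By Proposition \ref{prop:pure} and \eqref{eq:label}, for each fixed $x\in\R^d$ the field $u$ is almost surely constant on the rational points near $x$. Define $u(x)$ to be this constant. Then $u_n(x)\to u(x)$ in probability, $u$ is continuous in probability, and
\begin{equation}\label{eq:uperiodic}
u(x+z)=u(x)+m\cdot z\quad(z\in\Z^d),\qquad\E|u(x)-m\cdot x|\le C.
\end{equation}
Statements about $u$ on an infinite set will refer to the rational points of that set.

To restore the symmetries we sum over even shifts. Let $\mu_n$ be the counting measure on $\QP_m$ divided by $Z_m$, and let $\nu$ be the sum of the laws of $u+a$ over $a\in2\Z$. Given points $x_1,\dots,x_N$ and $\alpha\in\Z^N$, put
\[
q(\alpha)=\nu\big(u(x_i)=\alpha_i\text{ for all }i\big)=\lim_n\mu_n\big(u_n(x_i)=\alpha_i\text{ for all }i\big)\le1 .
\]

\begin{lemma}\label{lem:lattice}
The finite-dimensional distributions of $\nu$ are invariant under $u\mapsto u(\cdot+y)+a$ for all $y\in\R^d$ and $a\in\Z$. Each function $q$ is log-supermodular.
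\end{lemma}

\begin{proof}
The measure $\mu_n$ is invariant under $h\mapsto h(\cdot+w)+a$ whenever $w\in\Z^d$ and $|w|\equiv a\pmod2$. Take $w=ny+O(1)$ of this parity, and use Proposition \ref{prop:pure} and \eqref{eq:label}. This proves the invariance.

Let $M_\alpha(\eta)$ be the set of $h\in\QP_m$ such that, for each $i$, we have $|h-\alpha_i|\le1$ on all but a proportion $\eta$ of $Q_n(x_i,\rho)$. Then
\[
M_\alpha(\delta)\vee M_\beta(\delta)\subset M_{\alpha\vee\beta}(2\delta),\qquad M_\alpha(\delta)\wedge M_\beta(\delta)\subset M_{\alpha\wedge\beta}(2\delta).
\]
For good $h$, Lemma \ref{lem:typical}(b) shows that in a $j$-pure cube $|h-j|\le1$ outside a proportion $\delta$. It also shows that each of $\{h>j\}$ and $\{h<j\}$ covers at least a fifth of the cube. So if $h$ is good and all the cubes $Q_n(x_i,\rho)$ are pure, then for $\eta\in\{\delta,2\delta\}$ we have $h\in M_\alpha(\eta)$ exactly when $u_n(x_i)=\alpha_i$ for all $i$. Any $h$ has at most two even shifts in $M_\alpha(\eta)$. By Proposition \ref{prop:pure}, $\mu_n(M_\alpha(\eta))$ therefore tends to $q(\alpha)$ as $n\to\infty$ and then $\rho\to0$. Now apply Theorem \ref{thm:AD} to the counting measure on $\QP_m$.
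\end{proof}

The next lemma transfers information from $u$ back to $h$.

\begin{lemma}\label{lem:density}
There is an $\eps_0=\eps_0(d)>0$ with the following property. Let $x$ and $\rho\le\frac14$ be rational, and let $F\subset\Box(x,2\rho)$ be a finite union of polytopes whose complement in $\Box(x,2\rho)$ has volume at most $\eps_0\rho^d$. Let $E$ be the event that $u=j$ on $F$ and $u\in\{j,j+1\}$ on $\Box(x,2\rho)$. Then
\[
\P\big(E\text{ holds and $Q_n(x,\rho)$ is not $j$-pure}\big)\to0 .
\]
\end{lemma}

\begin{proof}
Let $Q=Q_n(x,\rho)$, with radius $R$, and fix a small $\eta>0$. Divide $\Box(x,2\rho)$ into equal small cubes, and consider the corresponding lattice cubes. Retain those which are pure and whose doubles lie in $2Q$. By Proposition \ref{prop:pure}, if the division is fine enough and $n$ is large, then with probability at least $1-\eta$ the retained cubes cover all but $\eta R^d$ vertices of $2Q$.

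On $E$, by \eqref{eq:label} and with probability tending to one, each retained cube is $j$-pure or $(j+1)$-pure, and is $j$-pure if its center is in $F$. A retained $j$-pure cube is disjoint from $K_j(Q)$. So $|K_j(Q)|\le(\eps_0+2\eta)R^d$ for a fine enough division.

For good $h$, the retained cubes contribute at most $5^d2^p(\Lambda_0+1)R^d$ to $\sum_{2Q}|h-j|^p$. By Lemma \ref{lem:moments}, $\sum_{2Q}|h-j|^{2p}\le R^d/\eta$ except with probability $O(\eta)$. In that case the uncovered vertices contribute at most $R^d$, by Cauchy--Schwarz. Apply Lemma \ref{lem:clear} with $\Lambda=1+5^d2^p(\Lambda_0+1)$ and $\eps_0=\eps(\Lambda)/2$, and let $\eta\to0$.
\end{proof}

\begin{cor}\label{cor:slab}
For each $\eta>0$ there is a $c>0$ such that the following holds with probability tending to one. Whenever $y\in\Z^d$ and $u=j$ on the slab $\{x:|\theta\cdot(x-y/n)|\le\eta\}$, the vertex $y$ lies in a $j$-pure cube of radius at most $n/4$, at distance at least $cn$ from its complement.
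\end{cor}

\begin{proof}
Take $\rho\le\frac14$ with $1/\rho\in\Z$ and $3\rho|\theta|\le\eta$. Apply Lemma \ref{lem:density} with $F=\Box(x,2\rho)$ to the points $x\in\frac\rho4\Z^d$. Modulo $\Z^d$ there are finitely many of them, and each $u(x)$ is almost surely finite.
\end{proof}

\subsection{The steps are flat}

Define the set of monotone directions
\[
S=\{v\in\R^d:u(v)\ge u(0)\text{ almost surely}\}.
\]
It is closed by continuity in probability, and closed under addition by translation invariance.

\begin{propos}\label{prop:cone}
The set $S$ contains a convex cone with non-empty interior.
\end{propos}

\begin{proof}
Let $T$ be the set of limits of $v_i/|v_i|$ over sequences $v_i\to0$ in $S\setminus\{0\}$. Integer multiples of the $v_i$ approximate every point on the limiting ray. So $S$ contains the convex cone generated by $T$, and it suffices to show that $T$ spans $\R^d$.

Suppose that a unit vector $w$ is orthogonal to $T$. For any $\eta>0$ and all small rational $\rho$, the compact set
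\[
F=\{v\in\Box(0,2\rho):|v\cdot w|\ge\eta\rho\}
\]
is then disjoint from $S$. Choose $\eta$ so that $F$ meets the volume condition of Lemma \ref{lem:density}. Take $\rho$ small enough that $u$ is constant on $\Box(0,2\rho)$ with positive probability.

Consider events of the form $\{\alpha\le u\le\beta\text{ on }\Q^d\}$, where $\alpha,\beta$ take values in $\Z\cup\{\pm\infty\}$ and $\alpha(0)=\beta(0)\in\Z$. Each is a decreasing limit of events depending on finitely many points. By Lemma \ref{lem:lattice} and Theorem \ref{thm:AD}, if two such events have positive $\nu$-measure, then so does the event given by the pointwise maxima of their bounds, and so does the one given by the minima.

For $v\in F$ we have $\nu(u(0)=1,\,u(v)\le0)>0$, since $v\notin S$ and $\nu$ is invariant under adding integers. By local constancy, the same holds with $u\le0$ on some neighborhood of $v$. Cover $F$ by finitely many of these neighborhoods and take minima. This gives
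\[
\nu\big(u(0)=1,\ u\le0\text{ on }F\big)>0.
\]
Take the maximum with the event $\{u=0\text{ on }\Box(0,2\rho)\}$, and then the minimum with the event $\{u=1\text{ on }\Box(0,2\rho)\}$. We obtain
\[
\nu\big(u(0)=1,\ u=0\text{ on }F,\ u\in\{0,1\}\text{ on }\Box(0,2\rho)\big)>0 .
\]
So for some $j$, the event $E$ of Lemma \ref{lem:density} and the event $u(0)=j+1$ occur together with positive probability. This contradicts that lemma and \eqref{eq:label}.
\end{proof}

If $k=0$ then $S\supset\Z^d$ as well. Hence $S=\R^d$ and $u$ is constant. For $k\ge1$ we have the following.

\begin{propos}\label{prop:flat}
There are random numbers $t_j$, $j\in\Z$, with $t_j<t_{j+1}$ and $t_{j+k}=t_j+1$, such that for each fixed $x$, almost surely,
\[
u(x)=j\quad\Longleftrightarrow\quad t_j<\theta\cdot x<t_{j+1}.
\]
\end{propos}

\begin{proof}
By \eqref{eq:uperiodic}, $\theta\cdot v\ge0$ on $S$. So we may fix $v$ in the interior of the cone with $\theta\cdot v=1$. For $y\in\theta^\perp$ let
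\[
\phi_j(y)=\inf\{s\in\Q:u(y+sv)\ge j\}.
\]
This is finite by \eqref{eq:uperiodic}. For fixed $s$, almost surely $u(y+sv)\ge j$ if and only if $\phi_j(y)<s$, and $\phi_j(y)\ne s$. Since $v$ is interior to the cone, there is a deterministic $L$ with $|\phi_j(y)-\phi_j(y')|\le L|y-y'|$ almost surely.

Fix an integer $N$ and finitely many pairs $(j_i,y_i)$, and put $X_i=\lfloor N\phi_{j_i}(y_i)\rfloor$. Each event $\{X=a\}$ is determined by the values of $u$ at finitely many of the points $y_i+sv/N$, $s\in\Z$. These values are non-decreasing in $s$. On such arrays, $X$ turns maxima into minima and minima into maxima. Hence Lemma \ref{lem:lattice} and Theorem \ref{thm:AD} show that
\begin{equation}\label{eq:X}
a\mapsto\nu(X=a)\text{ is log-supermodular and invariant under }a\mapsto a+\one .
\end{equation}
The event $\{\lfloor N\phi_j(0)\rfloor=0\}$ has finite measure, at most $\E|u(v/N)-u(0)|$. Its measure is positive because its translates along $v$ cover the space. Let $\hat\nu$ be $\nu$ conditioned on this event. By translation invariance along $v$, the $\hat\nu$-law of any difference $\phi_{j'}(y)-\phi_j(0)$ does not depend on $N$.

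\emph{Flatness.} Fix $j$ and $y\in\theta^\perp$, and take $X_i=\lfloor N\phi_j(iy/N)\rfloor$ for $0\le i\le N$. Then $|X_i-X_{i-1}|\le L|y|+1$. Let $a,b\in\Z^{i+1}$ be two possible values of $(X_0,\dots,X_i)$ which differ only in that $b_i=a_i+s$, with $s\ge0$. Then $a\le b\le a+s\one$. By \eqref{eq:X} and Theorem \ref{thm:AD},
\[
\E[X_N\mid a]\le\E[X_N\mid b]\le\E[X_N\mid a+s\one]=\E[X_N\mid a]+s .
\]
So under $\hat\nu$ the Doob martingale of $X_N$ has $N$ increments, each bounded by $2(L|y|+1)$, and $\Var X_N=O(N)$. But $X_N/N$ is within $1/N$ of $\phi_j(y)-\phi_j(0)$, whose law does not depend on $N$. This difference is therefore almost surely equal to a constant $\chi(y)$.

Translation invariance makes $\chi$ additive. Periodicity makes it vanish on $\Z^d\cap\theta^\perp$, and it is Lipschitz. So $\chi=0$. Put $t_j=\phi_j(0)$. These numbers describe $u$ as claimed, with $t_j\le t_{j+1}$, and \eqref{eq:uperiodic} gives $t_{j+k}=t_j+1$.

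\emph{Distinctness.} Let $g$ be the $\hat\nu$-law of $G=\lfloor Nt_{j+1}\rfloor-\lfloor Nt_j\rfloor\ge0$. Apply \eqref{eq:X} to $(\lfloor Nt_j\rfloor,\lfloor Nt_{j+1}\rfloor)$ at the points $(0,r+s)$ and $(s,s)$. This gives $g(0)g(r+s)\le g(r)g(s)$ for $r,s\ge0$. Summing over $r$ and $s$,
\[
\hat\nu(t_{j+1}=t_j)\le g(0)\le\frac1{\E_{\hat\nu}[G+1]}\le\frac1{N\,\E_{\hat\nu}[t_{j+1}-t_j]} .
\]
The last expectation does not depend on $N$. It is positive, since otherwise invariance under adding $1$ would make all the $t_j$ equal. Letting $N\to\infty$ completes the proof.
\end{proof}

\section{Exchanging Steps}\label{sec:exchange}

Fix $\theta$ and the parity of $n$. By a diagonal argument, take a subsequence along which the limit exists for all $m=k\theta$ with $k\ge0$ of this parity. Write $q_k$ for the corresponding functions $q$.

\subsection{The exchange inequality}

Take points $x_1,\dots,x_N$ with $\theta\cdot x_1<\dots<\theta\cdot x_N<\theta\cdot x_1+1$, and an index $1<r\le N$. Let $\alpha,\alpha'\in\Z^N$ satisfy $\alpha_1=\alpha'_1$, and suppose that $\kappa=\alpha_r-\alpha'_r$ is even. Define $\beta,\beta'$ by exchanging the increments up to index $r$:
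\[
(\beta_i,\beta_i')=\begin{cases}(\alpha_i',\alpha_i)&i\le r,\\(\alpha_i-\kappa,\alpha'_i+\kappa)&i>r.\end{cases}
\]

\begin{lemma}\label{lem:exchange}
If $k,k',k-\kappa,k'+\kappa\ge0$ have the parity of $n$, then
\[
Z_{k\theta}Z_{k'\theta}\big(q_k(\alpha)q_{k'}(\alpha')-o(1)\big)\le Z_{(k-\kappa)\theta}Z_{(k'+\kappa)\theta}\big(q_{k-\kappa}(\beta)q_{k'+\kappa}(\beta')+o(1)\big).
\]
\end{lemma}

\begin{proof}
Consider the pairs $(h,h')\in\QP_{k\theta}\times\QP_{k'\theta}$ whose fields $u_n$ take the values $\alpha$ and $\alpha'$ at the points $x_i$. Their number is $Z_{k\theta}Z_{k'\theta}(q_k(\alpha)q_{k'}(\alpha')+o(1))$. For a small $\eta>0$ put
\[
H_1=\{y:\theta\cdot y>(\theta\cdot x_1+\eta)n\},\quad H_2=\{y:\theta\cdot y>(\theta\cdot x_r+\eta)n\},\quad \kappa_1=0,\quad\kappa_2=\kappa .
\]
Let $G_i$ be the union of $H_i$ and the clusters of $\{h-h'\ne\kappa_i\}$ which meet $\extb H_i$. Then $h-h'=\kappa_i$ on $\extb G_i$. Call the pair \emph{separable} if all these clusters have diameter at most $\ell$.

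By Proposition \ref{prop:flat}, the probability that either limiting field has a step in $[\theta\cdot x_1,\theta\cdot x_1+2\eta]$ or in $[\theta\cdot x_r,\theta\cdot x_r+2\eta]$ tends to zero with $\eta$. When there is no such step, Corollary \ref{cor:slab} and \eqref{eq:pair} give separability with probability tending to one. So the number of non-separable pairs, divided by $Z_{k\theta}Z_{k'\theta}$, tends to zero as $n\to\infty$ and then $\eta\to0$.

Choose $z\in\Z^d$ with $\theta\cdot z=1$. For a separable pair define
\[
(g,g')=\begin{cases}(h',h)&\text{on }G_1\setminus G_2,\\(h-\kappa,h'+\kappa)&\text{on }G_2\setminus(G_1+nz),\end{cases}
\]
and extend $g$ and $g'$ with slopes $(k-\kappa)\theta$ and $(k'+\kappa)\theta$. On $(G_2-nz)\setminus G_1$ this gives $(g,g')=(h,h')$. The formulas on the two sides of each cut agree on $\extb G_i$, so $g$ and $g'$ are height functions. Their fields $u_n$ take the values $\beta$ and $\beta'$ at the points $x_i$.

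Within distance $\sqrt n$ of $\extb H_i$, the set $\{g-g'\ne-\kappa_i\}$ equals $\{h-h'\ne\kappa_i\}$. Hence $(g,g')$ determines $G_1$ and $G_2$, and so determines $(h,h')$. The map is injective, and the lemma follows.
\end{proof}

\subsection{The law of the steps}

\begin{propos}\label{prop:uniform}
For $k\ge1$, the $\nu$-distribution $\lambda$ of $(t_1,\dots,t_k)$ is a multiple of Lebesgue measure on $\Omega=\{t_1<\dots<t_k<t_1+1\}$. The set $\{t_j\bmod1\}$ has the law of $k$ independent uniform points.
\end{propos}

\begin{proof}
By Lemma \ref{lem:lattice}, $\lambda$ is invariant under adding multiples of $\one$, and under the rotation $(t_1,\dots,t_k)\mapsto(t_2,\dots,t_k,t_1+1)$. This settles the first claim for $k=1$, so let $k\ge2$. Let $\Omega_\eps$ be the convex set of points of $\Omega$ whose $k$ cyclic gaps all exceed $\eps$. On it define
\[
\psi(s)=\lambda\big(s+(0,\eps)^k\big).
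\]
This function is finite. It is continuous, because no $t_j$ has atoms.

Each point of $\Omega_\eps$ has a box neighborhood, and numbers $a_1<\dots<a_{k+1}=a_1+1$, such that $a_j<s_j<s_j+\eps<a_{j+1}$ for all $s$ in the box and all $j$. Let $s,s'$ lie in this box. Apply Lemma \ref{lem:exchange} with $k'=k$ and $\kappa=0$, taking $\theta\cdot x_1=a_1$, $\theta\cdot x_r=a_2$, and further points at the levels $s_j,s_j+\eps,s'_j,s'_j+\eps$. Sum over the value vectors which make up the two events. We get $\psi(s)\psi(s')\le\psi(\tilde s)\psi(\tilde s')$, where $\tilde s,\tilde s'$ are obtained by exchanging the first coordinates of $s$ and $s'$. Exchanging them back gives equality. By the rotation symmetry,
\begin{equation}\label{eq:product}
\psi(s)\psi(s')\text{ is unchanged by exchanging the $j$th coordinates, for any $j$.}
\end{equation}
Taking $s'=s+t\one$ and using invariance under diagonal shifts, we find that for small $t$, locally uniformly in $s$,
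\begin{equation}\label{eq:midpoint}
\psi(s)^2=\psi(s+te_j)\,\psi(s-te_j).
\end{equation}

By \eqref{eq:midpoint}, the set $\{\psi>0\}$ is both open and closed in $\Omega_\eps$. Suppose it is not empty. By \eqref{eq:product}, $\log\psi$ is locally a sum of functions of one coordinate. By \eqref{eq:midpoint}, each of them is affine. So $\log\psi$ is affine on $\Omega_\eps$. The rotation symmetry makes its $k$ coefficients equal, and the diagonal symmetry makes their sum zero. Thus $\psi$ is constant in either case. Letting $\eps\to0$ proves the first claim.

The set $\{t_j\bmod1\}$ is unchanged by adding an integer to $u$. Its law under $\P$ is therefore its law under $\nu$ conditioned on $u(0)=0$, an event of measure $\frac12$. This event is $\{0<t_1<\dots<t_k<1\}$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Take two points $x_1=0$ and $x_2$ with $\theta\cdot x_2=\frac12$. By Proposition \ref{prop:uniform}, and since $u$ is constant for $k=0$,
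\[
q_k(0,i)=\tfrac12\tbinom ki2^{-k}.
\]
For $k\ge2$, apply Lemma \ref{lem:exchange} to the slopes $(k+2)\theta,(k-2)\theta$ with $\alpha=(0,2)$ and $\alpha'=(0,0)$. Apply it again to the slopes $k\theta,k\theta$ with $\alpha=(0,0)$ and $\alpha'=(0,2)$. The two inequalities give
\[
\binom{k+2}2Z_{(k+2)\theta}Z_{(k-2)\theta}=(1+o(1))\binom k2Z_{k\theta}^2 .
\]
Every sequence of $n$ has a subsequence along which this holds, so it holds in general. It says that the second differences of $k\mapsto\log(k!\,Z_{k\theta})$ tend to zero. Let $k_0\in\{0,1\}$ be the parity of $n$, and choose $A_n,z_n$ so that the formula of the theorem is exact for $k_0$ and $k_0+2$. It then holds for every fixed $k$.

Proposition \ref{prop:area}(b) and $Z_{k_0\theta}\le F_n$ give $z_n\ge e^{-Cn^{d-1}}$. Since $\A\ge kn^{d-1}$ on $\QP_{k\theta}$, that proposition also gives $Z_{k\theta}/Z_{k_0\theta}\le e^{(C-ck)n^{d-1}}$, with $C,c$ independent of $k$. A large fixed $k$ yields $z_n\le e^{-cn^{d-1}}$.
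\end{proof}

\subsection{Proof of Theorem \ref{thm:steps}}

It suffices to prove the theorem along a subsequence of any given sequence of admissible $n$. We use the coupling of Section \ref{sec:limit}, in which the $t_j$ have the required law by Proposition \ref{prop:uniform}. Choose $\eta<\eps/2$ so small that all gaps $t_{j+1}-t_j$ exceed $10\eta$ with probability at least $1-\eps/2$, and assume this event. With probability tending to one, $h$ is good, $\A(h)\le Cn^{d-1}$, \eqref{eq:attached} holds, and so does the conclusion of Corollary \ref{cor:slab}. Assume these events too.

Every vertex $y$ with $t_j+\eta\le\theta\cdot y/n\le t_{j+1}-\eta$ now lies deep inside a $j$-pure cube. The second item of the theorem follows from parts (a) and (b) of Lemma \ref{lem:typical}, as $\delta_d\ge6\delta$.

For the first item, fix $j$ and start from $Y=\{\hat h\le j-1\}$. By \eqref{eq:hat1}, the edges leaving $Y$ lead from height $j-1$ to height $j$, and they project to at most $\A(h)$ edges of the torus. By \eqref{eq:hat2} and \eqref{eq:attached}, every cluster of $\{h\le j-1\}$ in $\Z^d$ of diameter above $\ell$ lies in $Y$. Likewise every such cluster of $\{h\ge j\}$ lies in $Y^c$. Put
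\[
H^-=\{y:\theta\cdot y\le(t_j-2\eta)n\},\qquad H^+=\{y:\theta\cdot y\ge(t_j+2\eta)n\}.
\]
Each vertex of $\intb H^-$ lies deep inside a $(j-1)$-pure cube. A nearby vertex which is not in a positive island of $h-(j-1)$ is joined to the outside of that cube within $\{h\le j-1\}$, and so belongs to $Y$. Hence the clusters of $Y^c$ meeting $\intb H^-$ lie in islands and have diameter at most $\ell$. In the same way, the clusters of $Y$ meeting $\intb H^+$ have diameter at most $\ell$.

Add to $Y$ the half-space $H^-$ and the former clusters. Remove from it $H^+$ and the latter clusters. The resulting set contains $H^-$ and avoids $H^+$, and every edge leaving it also leaves $Y$. Take its cluster containing $H^-$, and add to this all clusters of its complement other than the one containing $H^+$. Call the result $U_j$. Then $U_j$ and $U_j^c$ are connected, $H^-\subset U_j\subset(H^+)^c$, and every edge leaving $U_j$ leaves $Y$.

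The construction commutes with translations by $n\Z^d$, so $U_j+nz=U_{j+m\cdot z}$. If $\theta_i\ne0$, every line in direction $e_i$ meets $\partial U_j$, which gives the lower bound $n^{d-1}$ on the area. The assumption on the gaps makes the $U_j$ nested, and shows that $U_{j+1}\setminus U_j$ contains the connected slab $\{t_j+3\eta\le\theta\cdot y/n\le t_{j+1}-3\eta\}$. A vertex of $U_{j+1}\setminus U_j$ below this slab is joined to it by a path in $U_j^c$, and the path stays in $U_{j+1}$ until it arrives. The same argument with the roles reversed applies above the slab. Hence $U_{j+1}\setminus U_j$ is connected. \qed

\section{Remarks and Open Problems}

\begin{enumerate}
\item (Width of the interfaces) Our compactness argument gives no rate. Is each of the three interfaces within distance $O(\log n)$ of a diagonal hyperplane when $d$ is large? We also have not excluded further long level surfaces within distance $o(n)$ of the three hyperplanes, although we expect that there are none.

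\item (Low dimensions) It is natural to expect Theorem \ref{thm:main} for all $d\ge3$, with other densities in item 1. Our proof uses the size of the exponent in Theorem \ref{thm:peled}, and not only its positivity, through the bound $\delta\le d^{-3}$.

\item (More colors and positive temperature) Flatness and the separation of the steps were derived from the lattice structure of $\QP_m$. We know of no such structure for $q\ge4$ colors or at positive temperature. How many pure phases occupy a macroscopic part of the odd torus in those models? The answer depends on whether neighboring interfaces repel or bind.
\end{enumerate}

\end{document}
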